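\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sfl}{\mathrm{sf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The twistorial construction of Hitchin's metric on weakly parabolic moduli spaces for every $R>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We carry out the construction of Gaiotto, Moore and Neitzke for weakly parabolic $SL(2,\C)$-Higgs bundles for every $R>0$ and on the whole regular locus. The Fock--Goncharov coordinates satisfy an integral equation with finitely many source terms. These terms are absent for large $R$, and an example shows that they cannot be omitted for small $R$.

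The associated Riemann--Hilbert problem has exactly one solution that is continuous in $R\in(0,\infty)$ and semiflat in the limit $R\to\infty$. Its twistorial metric is Hitchin's $L^2$-metric. This gives an exact formula for $g_{L^2}-g_{\sfl}$ at every $R$, from which the predicted exponential rate of decay follows.
\end{abstract}

\tableofcontents

\section{Introduction}

Gaiotto, Moore and Neitzke (GMN) proposed in \cite{GMN10,GMN13} that the hyperk\"ahler metric of a Hitchin moduli space can be computed from a Riemann--Hilbert problem on the twistor sphere. The problem depends on a parameter $R>0$ which scales the Higgs field. For large $R$ it is to be solved by iterating an integral equation, see \cite{Nei}. For Ooguri--Vafa type models the iteration terminates, and these were treated by I.~Tulli \cite{Tul} and by L.~Fredrickson and M.~Zimet \cite{FZ}.

One prediction of the theory is that the $L^2$-metric approaches the semiflat metric exponentially fast on the regular locus $\M'$. Decay was proved in \cite{MSWW,DN19,Fre} for closed surfaces and in \cite{FMSW} for parabolic bundles, and T.~Mochizuki \cite{Moc} obtained explicit rates in rank two. The closest work to ours is that of M.~Holdt \cite{Hol} on weakly parabolic $SL(2,\C)$-Higgs bundles. For large $R$ he constructs a twistorial metric whose difference to $g_\sfl$ decays at the rate $2\pi|Z_\mu|$ given by the minimal active period. He excludes the walls of marginal stability and differentials with certain ring domains, and leaves open whether his metric is $g_{L^2}$.

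Hitchin's metric exists for all $R>0$, and numerical experiments for polynomial Higgs bundles \cite{DN20} suggest that the integral equation has a meaning beyond the asymptotic regime. In this article we treat Holdt's moduli spaces for \emph{all} $R>0$ and on \emph{all} of $\M'$. We do not use the results of \cite{Hol} in the proofs.

Here is an outline. A point $x\in\M'$ and a generic angle, normalised to be $0$, determine a triangulation with set of edges $T$ (sections \ref{s:higgs} and \ref{s:tri}). Local estimates that hold for every $R$ give a small flat section at each vertex (sections \ref{s:local} and \ref{s:ivp}). Our unknowns are the Wronskians $a_e(\zeta)$ of these sections along the edges, divided by their semiflat values. They give the Fock--Goncharov coordinates as
\begin{equation}\label{e:X}
\X_e=\X_e^{\sfl}\prod_{e'}a_{e'}^{\epsilon_{ee'}},\qquad
\X_e^{\sfl}=\exp\Big(\frac{\pi R}{\zeta}Z_e+i\theta_e+\pi R\zeta\overline{Z_e}\Big),
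\end{equation}
where $\epsilon$ is the exchange matrix of $T$. We collect all jumps on the boundary of the half-plane $\HH=\{\Re\zeta>0\}$. There they are given by the explicit rational functions $F_e(\X)$ of \eqref{e:F}, which form the spectrum generator of \cite{GMN13}. No assumption on walls or ring domains is then needed. The normalisation involves a real subspace $W\subset\C^T$, defined by abelian integrals on the spectral curve, for which $\Re\colon W\to\R^T$ is an isomorphism.

\begin{theorem}\label{t:A}
For every $x\in\M'$ and every $R>0$ the functions $a_e$ solve the Riemann--Hilbert problem of Definition \ref{d:RH}. Each has finitely many zeros $\zeta_{e,j}$ in $\HH$, listed with multiplicity, and after an arbitrarily small change of the angle none on $\partial\HH$. Orient $i\R$ upwards and define the complex measure
\[
\mu_e=\frac1{2\pi i}\,d\log F_e(\X)\big|_{i\R}+\sum_j\big(\delta_{\zeta_{e,j}}-\delta_{-1/\overline{\zeta_{e,j}}}\big).
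\]
Then for $\zeta\in\HH$
\begin{equation}\label{e:int}
a_e(\zeta)=\exp\Big(y_e+\int\log\Big(1-\frac\zeta{\zeta'}\Big)d\mu_e(\zeta')\Big),
\qquad y\in W,\quad \Re y_e=\frac12\int\log|\zeta'|\,d\mu_e(\zeta').
\end{equation}
For large $R$ there are no zeros, and \eqref{e:int} is solved by iteration starting from $a=1$.
\end{theorem}

Without zeros, \eqref{e:int} is an equation with the kernel of GMN, see \eqref{e:gmn}. The zeros contribute source terms of the kind found by P.~Dorey and R.~Tateo \cite{DT} for excited states in the thermodynamic Bethe ansatz. For small $R$ no contraction argument is available, so the main question is whether the problem still determines the solution. We show that the solution never bifurcates.

\begin{theorem}\label{t:B}
Fix $x\in\M'$. The solution $a=a(R)$ is real-analytic in $R\in(0,\infty)$, and its graph is a connected component of the set of all pairs $(R,\text{solution})$. For every $R_1\ge0$ it is the only continuous family of solutions on $(R_1,\infty)$ that tends to $1$ as $R\to\infty$.
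\end{theorem}

Here solutions carry the topology of uniform convergence. The source terms are really needed. The original problem, which asks for coordinates with values in $\C^\times$, does not describe Hitchin's equations for all $R$.

\begin{theorem}\label{t:C}
On the four-punctured sphere fix residues with $\sum\pm m_p\ne0$ for all signs, and a differential $q$ with simple zeros for which $0$ is a generic angle. There are parabolic weights and an edge $e$ with the following property. For every sufficiently small $R$ there is a point $x_R\in\M'$ at which $a_e(1)=0$ and the coordinates $\X_{e'}(1)$ do not all lie in $\C^\times$. The differential of $x_R$ tends to $q$ as $R\to0$.
\end{theorem}

These three theorems are proved in sections \ref{s:coord} and \ref{s:RH}. In section \ref{s:metric} we obtain the metric. Let $\ell(x)$ be the length of the shortest saddle connection, so that $4\ell=2\pi|Z_\mu|$ in Holdt's notation.

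\begin{theorem}\label{t:D}
For every $R>0$ the twistorial metric built from the $\X_e$ equals $g_{L^2}$ on all of $\M'$. With $k_e=\int\zeta'^{-1}d\mu_e(\zeta')$ the K\"ahler forms of $g_{L^2}$ and $g_\sfl$ satisfy
\begin{equation}\label{e:metric}
\omega_I-\omega_I^{\sfl}=\sum_e\big(i\,dy_e\wedge d\theta_e-\pi R\,dk_e\wedge dZ_e\big)+\frac12\sum_{e,e'}\epsilon_{ee'}\,dy_e\wedge dy_{e'}.
\end{equation}
As $R\to\infty$ one has $g_{L^2}-g_\sfl=O(R^5e^{-4R\ell(x)})$, locally uniformly on $\M'$ and with respect to any fixed metric.
\end{theorem}

We have not tried to optimise the power of $R$. Nor do we classify all solutions of the Riemann--Hilbert problem at a single value of $R$, see Remark \ref{r:other}.

Several ingredients are borrowed. The $a_e$ are Jost functions in the sense of scattering theory \cite{ZS}, and Wronskians appear as solutions of integral equations in \cite{Gai}. The two-form of section \ref{s:coord} is Penner's \cite{Pen}. Its relation to the Atiyah--Bott form is known \cite{FG,HN}, and using it to identify the two metrics was suggested by A.~Neitzke at the end of \cite{Hol}. The proof of Theorem \ref{t:B} adapts the deformation theory of twistor lines \cite{HKLR} to the Riemann--Hilbert problem.

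\section{Weakly parabolic Higgs bundles}\label{s:higgs}

In this section we fix notation and state the known facts that we use.

Let $\mathcal C$ be a compact Riemann surface of genus $g$ with $n\ge1$ marked points, where $r:=3g-3+n\ge1$. Let $\mathcal C'$ be the complement of these points. For each marked point $p$ fix $m_p\in\C^\times$ and a weight with $0<|\alpha_p|<\frac12$. We consider rank two Higgs bundles $(E,\Phi)$ with trivial determinant and traceless $\Phi$. At $p$ the field $\Phi$ has a simple pole whose residue has eigenvalues $\mp m_p$, and the corresponding eigenlines carry the weights $\pm\alpha_p$. A Hermitian metric is \emph{adapted} if a holomorphic eigenframe of $\Phi$ has norms $|z|^{\pm\alpha_p+o(1)}$ near $p$. A Hecke modification and a twist by a fixed flat line bundle convert the conventions of \cite{FMSW,Hol} into these, without changing the metrics on the moduli space.

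The regular locus $\M'$ consists of the Higgs bundles for which $q=-\det\Phi$ has simple zeros. These are stable, and $\M'$ is a complex manifold of dimension $2r$. Let $\Sigma\to\mathcal C$ be the compact spectral curve and $L\to\Sigma$ the line subbundle on which $\Phi$ acts by $q^{1/2}$. A form on $\Sigma$ is \emph{odd} if the sheet involution changes its sign. The odd holomorphic $1$-forms have dimension $r$.

By \cite{Sim}, for each $x\in\M'$ and $R>0$ there is a unique adapted metric $h$ of determinant one whose Chern connection $D$ satisfies $F_D+R^2[\Phi,\Phi^*]=0$. Then
\[
\nabla(\zeta)=\frac R\zeta\Phi+D+R\zeta\Phi^*
\]
is flat for all $\zeta\in\C^\times$. The $L^2$-metric is hyperk\"ahler \cite{Nak,BB}, with holomorphic symplectic forms
\begin{equation}\label{e:varpi}
\varpi(\zeta)(\nu,\nu')=-\int_{\mathcal C'}\tr\big(\partial_\nu\nabla(\zeta)\wedge\partial_{\nu'}\nabla(\zeta)\big),
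\qquad \varpi(\zeta)=\zeta^{-1}\Omega+\omega_I-\zeta\overline\Omega .
\end{equation}
Here $\omega_I$ and $\Omega$ are the K\"ahler and holomorphic symplectic forms of the complex structure $I$ of $\M'$. This fixes our overall scale. As on any hyperk\"ahler manifold, $\varpi(\zeta)$ has rank $2r$ on the complexified tangent space, and its kernels for two different values of $\zeta$ are complementary.

For a function of $\zeta$ we write $f^*(\zeta)=\overline{f(-1/\bar\zeta)}$. Thus $\varpi^*=\varpi$ on real tangent vectors.

Finally, let $h_\infty$ be the limiting metric \cite{FMSW}, defined away from the zeros of $q$, with Chern connection $D_\infty$. It is flat and adapted, has determinant one, makes the eigenlines orthogonal, and depends real-analytically on $x$. Near a zero, in a frame with $\Phi=\left(\begin{smallmatrix}0&1\\z&0\end{smallmatrix}\right)dz$, it is comparable to $\diag(|z|^{1/2},|z|^{-1/2})$.

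\section{Triangulations and semiflat coordinates}\label{s:tri}

\subsection{The triangulation}

An angle is \emph{generic} for $q$ if there is no saddle connection in that direction. This excludes countably many angles. We rotate $\Phi$ and $\zeta$ together so that $0$ is generic. Then $\Re m_p\neq0$, and we choose the sign of the pair $(m_p,\alpha_p)$ so that $\Re m_p>0$.

The horizontal trajectories issuing from the zeros cut $\mathcal C'$ into strips. One trajectory from each strip gives an ideal triangulation with $|T|=2r+n$ edges and one zero in each triangle. This structure is stable under small changes of $q$ \cite{GMN13,BS}. We lift it to the universal cover of $\mathcal C'$, where degenerate triangles need no separate treatment, and call the vertices \emph{cusps}.

The horizontal trajectories running into a cusp $v$ fill a simply connected open set, the \emph{star} of $v$. On it let $w_v$ be a primitive of the branch of $q^{1/2}$ for which $\Re w_v\to+\infty$ along these trajectories. This selects a sheet of $\Sigma$ and an eigenline $L_v$. The star contains a \emph{horoball}, the lift of a small punctured disc about $p$. In a suitable coordinate $w_v=-m_p\log z$ there, and we call $-\log|z|$ the \emph{depth}. The stars of two adjacent cusps meet in a strip, where their sheets are opposite.

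For an edge $e$ number the vertices of the surrounding quadrilateral $v_1,\dots,v_4$ counterclockwise, with $e=v_1v_3$. Define the antisymmetric matrix $\epsilon$ and a pairing on $\C^T$ by
\[
(\epsilon u)_e=u_{12}-u_{23}+u_{34}-u_{41},\qquad \langle u,u'\rangle=\sum_e u_e(\epsilon u')_e .
\]
Let $z_+$ and $z_-$ be the zeros in the triangles $v_1v_2v_3$ and $v_3v_4v_1$. The cycle $\gamma_e$ crosses the strip from $z_+$ to $z_-$ on the sheet of $v_1$ and returns on the other sheet. Its period $Z_e=\frac1\pi\oint_{\gamma_e}q^{1/2}$ has $\Im Z_e<0$.

Let $\eta$ be a closed odd form with primitives $\phi_v$ on the stars. Then $\phi_v+\phi_{v'}$ is constant on the strip of $vv'$. Evaluating these constants at $z_\pm$ gives
\begin{equation}\label{e:alt}
-(\phi_1+\phi_2)+(\phi_2+\phi_3)-(\phi_3+\phi_4)+(\phi_4+\phi_1)=\oint_{\gamma_e}\eta .
\end{equation}

\subsection{Homology}

Let $[\eta]_e$ be the integral of $\eta$ along $e$ from $v_3$ to $v_1$ on the sheet of $v_1$. For odd $\eta$ this does not depend on the orientation of $e$. Let $K\subset\C^T$ consist of the vectors $u_e=c_p+c_{p'}$, where $p,p'$ are the ends of $e$ and $c\in\C^n$. Put
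\[
W=(K\cap\R^T)\oplus\{[\eta]:\eta\text{ odd and holomorphic on }\Sigma\}.
\]

\begin{lemma}\label{l:lin}
Closed odd forms on $\Sigma$ satisfy $(\epsilon[\eta])_e=\oint_{\gamma_e}\eta$ and $\langle[\eta],[\eta']\rangle=\int_\Sigma\eta'\wedge\eta$. Moreover $K=\ker\epsilon$, the pairing vanishes on $W$, and $\Re\colon W\to\R^T$ is an isomorphism.
\end{lemma}

\begin{proof}
The first formula is \eqref{e:alt} for the primitives that vanish at the cusps. The preimage of a triangle is a disc, on which $\eta'$ has a unique odd primitive. Across the two lifts of $e$ these primitives jump by $\pm\frac12\oint_{\gamma_e}\eta'$. Stokes' theorem gives $\int_\Sigma\eta'\wedge\eta=\sum_e[\eta]_e\oint_{\gamma_e}\eta'$, which is the second formula.

Hence the odd harmonic forms give a $2r$-dimensional subspace on which the pairing is nondegenerate. Clearly $K\subset\ker\epsilon$. Also $\dim K=n$, because the three sums on a triangle determine $c$ at its vertices. So $\C^T$ is the direct sum of these two spaces. The remaining claims follow from the Hodge decomposition.
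\end{proof}

\subsection{Semiflat coordinates}

Choose a $D_\infty$-parallel unit section $f_v^\infty$ of $L_v$. For adjacent cusps put
\[
s_v^{\sfl}=e^{-Rw_v/\zeta-R\zeta\overline{w_v}}f_v^\infty,\qquad \lambda^{\sfl}_{vv'}=s_v^{\sfl}\wedge s_{v'}^{\sfl},\qquad
\X_e^{\sfl}=-\frac{\lambda^\sfl_{12}\lambda^\sfl_{34}}{\lambda^\sfl_{23}\lambda^\sfl_{41}} .
\]
Then $\lambda^\sfl_{vv'}(\lambda^\sfl_{vv'})^*=1$. By \eqref{e:alt}, $\X^\sfl_e$ has the form given in \eqref{e:X}. This defines the angles $\theta_e$, which are the usual holonomy coordinates on the Hitchin fibres.

Deck transformations act by $g\cdot s^\sfl_v=\chi(g,v)s^\sfl_{gv}$. We make our choices at one cusp over each $p$, analytically in $x$, and transport them by fixed deck transformations. Then $\chi(g,v)$ is a power of a local monodromy eigenvalue, so it does not depend on $x$. Thus $d\log\lambda_e^\sfl$ is well defined for $e\in T$, where $d$ is the differential on $\M'$. The semiflat metric is the hyperk\"ahler metric with
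\begin{equation}\label{e:sf}
\varpi^\sfl(\zeta)=\frac12\sum_{e,e'}\epsilon_{ee'}\,d\log\lambda^\sfl_e\wedge d\log\lambda^\sfl_{e'} .
\end{equation}
Since $d\log\X^\sfl=\epsilon\,d\log\lambda^\sfl$, this is the inverse intersection pairing applied to $d\log\X^\sfl$. Up to the overall scale it is therefore the form used in \cite{GMN10,Hol}.

We fix $\vartheta_0>0$ so small that the following hold.
\begin{enumerate}
\item $|\arg m_p|<\frac\pi2-4\vartheta_0$ for all $p$.
\item $-\pi+2\vartheta_0<\arg Z_e<-2\vartheta_0$ for all $e$.
\item The ends of each edge are also joined by trajectories of angles $\pm2\vartheta_0$, which stay in its strip until they enter the horoballs.
\end{enumerate}
These conditions are open in $x$ and do not involve $R$. Let $S=\{|\arg\zeta|<\frac\pi2+\vartheta_0\}$. Let $\mathcal A$ be the Banach algebra of holomorphic functions on $S$ that are continuous on its closure in $\mathbb{CP}^1$. By the second condition there is $c>0$ with
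\begin{equation}\label{e:small}
|\X_e^\sfl|^{\pm1}\le e^{-cR(|\zeta|+1/|\zeta|)}\qquad\text{on }S\cap-S,\quad \pm\Im\zeta>0 .
\end{equation}

\section{Local description of the harmonic metric}\label{s:local}

\subsection{Decay away from the zeros}

In a local primitive $w$ of $q^{1/2}$ write $\Phi=\varphi\,dw$, so that $\varphi^2=1$, and put $\psi=\varphi^*-\varphi$. The eigenlines of $\varphi$ are holomorphic. Hence $D=D^\circ+B\,dw$, where $D^\circ$ preserves them and $B=\frac12(D_w\varphi)\varphi$ is off-diagonal. Thus
\begin{equation}\label{e:split}
\nabla(\zeta)=D^\circ+R\varphi\,(\zeta^{-1}dw+\zeta\,d\bar w)+B\,dw+R\zeta\psi\,d\bar w .
\end{equation}
Let $\rho$ be the distance to the zeros in the metric $|q|$. The next estimate is of a well-known type \cite{Min,DN19,Moc}.

\begin{lemma}\label{l:decay}
Where $R\rho\ge1$ one has $|\psi|+R^{-1}|B|\le C\sqrt{R\rho}\,e^{-4R\rho}$ with an absolute constant $C$. The same holds for their covariant derivatives of each order, taken in the metric $R^2|q|$.
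\end{lemma}

\begin{proof}
Scale so that $R=1$, and write $\varphi=\varphi_1+i\varphi_2$ with $\varphi_1,\varphi_2$ Hermitian. From $\varphi^2=1$ we get that they anticommute and that $\varphi_1^2=1+|\varphi_2|^2$ in the operator norm. Hitchin's equations give $\Delta\varphi=2[[\varphi,\varphi^*],\varphi]$ for the covariant Laplacian. Hence
\[
\Delta\varphi_2=16(1+|\varphi_2|^2)\varphi_2,\qquad \Delta|\varphi_2|\ge16|\varphi_2|+16|\varphi_2|^3 .
\]
A point is the centre of an immersed flat disc of radius $\rho$. Comparison with $\rho/(\rho^2-|w|^2)$ gives $|\varphi_2|\le1/\rho$. Comparison with a multiple of the Bessel function $I_0(4|w|)$ on the disc of radius $\rho-\frac12$ then gives $|\varphi_2|\le2/I_0(4\rho-2)$. The curvature is bounded, so interior estimates in a local Coulomb gauge bound the derivatives. Finally $\psi=-2i\varphi_2$ and $D_w\varphi=-D_w\psi$.
\end{proof}

Eigenvectors $f_\pm$ of $\varphi$ with eigenvalues $\pm1$ satisfy $2h(f_-,f_+)=-h(f_-,\psi f_+)$. So $\psi$ controls the angle between the eigenlines, and a $D^\circ$-parallel eigensection $f$ satisfies
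\begin{equation}\label{e:norm}
\big|d\log|f|_h\big|\le\tfrac12|B|\,|\psi|\,|dw| .
\end{equation}
On closed surfaces the form $\eta$ of the next lemma was introduced by Mochizuki \cite{Moc}.

\begin{lemma}\label{l:eta}
On $L$ one has $D^\circ=D_\infty+\eta$ with $\eta$ odd and holomorphic on $\Sigma$. There are $c_p\in\R$ such that the $D^\circ$-parallel section $f_v=\exp(c_p-\int_v\eta)f_v^\infty$ satisfies $|f_v|_h\to1$ at each cusp $v$ over $p$.
\end{lemma}

\begin{proof}
The commutator $[\Phi,\Phi^*]$ is off-diagonal and $dw\wedge dw=0$. So the diagonal part of Hitchin's equation says that $D^\circ$ is flat. Hence $\eta$ is a closed $(1,0)$-form away from the zeros and poles. It is odd because both connections preserve the determinant.

Near a zero use the eigenvectors $(1,\pm\sqrt z)$. The projections onto them are $O(|z|^{-1/2})$, while the pulled back connection form of $D$ is $O(|z|^{1/2})|d\sqrt z|$. So $D^\circ$ has connection form $dz/4z+O(1)\,d\sqrt z$ on $L$. The same holds for $D_\infty$, so $\eta$ extends.

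Near $p$ the closed form $d\log|f|_h$ decays exponentially in the depth. Hence $|f|_h$ is single-valued and has a positive limit. Both metrics are adapted, so the harmonic function $\log|f|_{h_\infty}=\mathrm{const}-\Re\int\eta$ is $o(\log|z|)$. Thus it extends over $p$, and so does $\eta$.
\end{proof}

\subsection{Dependence on parameters}

Over a small ball in $\M'$ take a holomorphic family of Higgs bundles with holomorphic eigenframes near the marked points. Identify the underlying smooth bundles, analytically in $x$, so that these frames are constant. Fix a metric $h_0$ of determinant one that equals $\diag(|z|^{2\alpha_p},|z|^{-2\alpha_p})$ in them. Give $\mathcal C'$ cylindrical ends, with $t=-\log|z|$. For small $\beta>0$ let $\mathcal D$ be the space of traceless Hermitian sections of class $C^{2,1/2}$ that lie in $\R\sigma_3+e^{-\beta t}C^{2,1/2}$ on each end, where $\sigma_3=\diag(1,-1)$. A related result for varying weights is in \cite{KW}.

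\begin{proposition}\label{p:ift}
Locally in $(x,R)$ one has $h=h_0e^u$ with $u\in\mathcal D$ real-analytic in $(x,R)$. This extends to $R=0$ near any $x$ whose underlying parabolic bundle is stable.
\end{proposition}

\begin{proof}
By Lemma \ref{l:decay} the matrix of $h$ in a normalised $D^\circ$-parallel eigenframe tends to the identity exponentially, with all derivatives. With Lemma \ref{l:eta} this gives $u\in\mathcal D$. For $R=0$ take the flat metric of Mehta and Seshadri \cite{MS}. In a unit eigenframe its off-diagonal entries are $O(|z|^{2|\alpha_p|}+|z|^{1-2|\alpha_p|})$, so again $u\in\mathcal D$.

Constant diagonal $u$ solve Hitchin's equation on the ends. So the equation defines a real-analytic map of $(x,R,u)$ into $e^{-\beta t}C^{0,1/2}$. Up to pointwise isomorphisms, its linearisation at a solution is a self-adjoint operator with quadratic form $\|D\dot u\|^2+cR^2\|[\Phi,\dot u]\|^2$, $c>0$. On each end it is asymptotic to $-\partial_t^2+A$, where $A\ge0$ acts on the circle and has kernel $\R\sigma_3$. For $R=0$ this uses $2\alpha_p\notin\mathbb Z$.

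By \cite{LM} such an operator is Fredholm of index $-n$ on $e^{-\beta t}C^{2,1/2}$, hence of index $0$ on $\mathcal D$. By integration by parts an element of the kernel is parallel and commutes with $R\Phi$, so it vanishes by stability. The analytic implicit function theorem and the uniqueness of $h$ finish the proof.
\end{proof}

In the unitary gauge given by $e^{u/2}$ the variations $\partial_\nu\nabla$ decay exponentially. They are put into Coulomb gauge by a bounded infinitesimal gauge transformation, found by inverting the same operator. By Stokes' theorem we may therefore use them in \eqref{e:varpi}.

\section{Small flat sections for arbitrary $R$}\label{s:ivp}

As in \cite{Tul,Hol} we obtain the sections from a Volterra equation. Its kernel only has to be integrable, and for this $R$ need not be large.

\begin{proposition}\label{p:jost}
For every cusp $v$ and $\zeta\in S$ there is a unique $\nabla(\zeta)$-flat section $s_v$ such that
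\begin{equation}\label{e:jost}
e^{Rw_v/\zeta+R\zeta\overline{w_v}}s_v-f_v\longrightarrow0
\end{equation}
uniformly as the depth tends to infinity. For an edge $e=vv'$ put $a_e=(s_v\wedge s_{v'})/\lambda^\sfl_{vv'}$. Then $a_e\in\mathcal A$ and $a_e(\infty)\ne0$. Moreover $a_e(0)=e^{y_e}$, where
\[
y_e=c_p+c_{p'}+[\eta]_e,\qquad\text{so that } y\in W.
\]
Both $s_v$ and $a\in\mathcal A^T$ are real-analytic in $(x,R)$.
\end{proposition}

\begin{proof}
Call a piecewise smooth path into $v$ \emph{admissible} if $|\arg dw_v|<3\vartheta_0$ and $\Re(dw_v/\zeta)>0$ along it. Its depth grows linearly with arc length. Complete $f_v$ to a $D^\circ$-parallel eigenframe and write $s=e^{-Rw_v/\zeta-R\zeta\overline{w_v}}\,Y$. By \eqref{e:split} flatness means
\[
\dot Y=\diag(0,2\kappa)Y-VY,\qquad \kappa=R(\dot w/\zeta+\zeta\dot{\bar w}),\qquad V=B\dot w+R\zeta\psi\dot{\bar w}.
\]
Here $\Re\kappa>0$, and $V$ is bounded and integrable by Lemma \ref{l:decay}. A solution tends to $(1,0)$ if and only if
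\begin{equation}\label{e:volt}
Y(t)=\binom10+\int_t^\infty\diag\big(1,e^{-2\int_t^{t'}\kappa}\big)V(t')Y(t')\,dt' .
\end{equation}
The $N$th iterate of this integral operator has norm at most $(\int|V|)^N/N!$. So there is a unique bounded solution, and
\begin{equation}\label{e:bound}
|Y(t)-(1,0)|\le\exp\Big(\int_t^\infty|V|\Big)-1 .
\end{equation}

Define $s_v$ using one admissible straight line in the horoball. Any deep point is joined to this line by an admissible segment of slightly different direction. Along the resulting broken path $\int|V|$ tends to $0$ with the depth of the point. This proves \eqref{e:jost}, and hence that $s_v$ solves \eqref{e:volt} along every admissible path. By uniqueness $g\cdot s_v=\chi(g,v)s_{gv}$, so $a_e$ depends only on $e\in T$.

For $\pm\arg\zeta\ge0$ use the trajectory of angle $\pm2\vartheta_0$ from $v'$ to $v$. It is admissible for both ends, with $\Re\kappa\ge cR(|\zeta|+1/|\zeta|)$ up to $\partial S$. In the frame $(f_v,f_{v'})$, evaluation of the Wronskian near $v'$ gives
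\begin{equation}\label{e:aY}
a_e=\frac{f_v\wedge f_{v'}}{f^\infty_v\wedge f^\infty_{v'}}\,Y_1(-\infty)=e^{y_e}\,Y_1(-\infty).
\end{equation}
This is holomorphic in $\zeta$ and continuous up to the boundary rays. As $\zeta\to0$, equation \eqref{e:volt} gives first $Y_2=O(\zeta)$ and then $Y_1=1+O(\zeta)$. Near $\zeta=\infty$ exchange $(\Phi,w,\zeta)$ with $(\Phi^*,\bar w,1/\zeta)$. Since $B$ and $\psi$ decay exponentially, the corresponding parallel eigensection of $\varphi^*$ can be normalised to be asymptotic to $f_v$. So the same $s_v$ results, and $a_e$ has a nonzero limit at $\infty$.

For nearby $(x,R)$ keep the same paths. By Proposition \ref{p:ift}, $\dot w\in L^\infty$ and $B,\psi\in L^1\cap L^\infty$ are real-analytic in $(x,R)$, as are the frames. They extend holomorphically to a complex neighbourhood of the parameters, on which the lower bound for $\Re\kappa$ persists. Then \eqref{e:bound} gives uniformly bounded holomorphic extensions of $a_e$ for $|\zeta|\le2$, and likewise for $|\zeta|\ge\frac12$. This proves analyticity.
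\end{proof}

\section{The coordinates and their derivatives}\label{s:coord}

Put $\lambda_{vv'}=s_v\wedge s_{v'}$ for any two cusps. The Fock--Goncharov coordinates are $\X_e=-\lambda_{12}\lambda_{34}/\lambda_{23}\lambda_{41}$. They are meromorphic on $S$ and satisfy \eqref{e:X}.

\subsection{Nondegeneracy of the decoration}

For small $R$ some $\lambda_e$ may vanish. The next lemma limits how far the decoration can degenerate.

\begin{lemma}\label{l:three}
For every $\zeta\in S$ the sections $s_v(\zeta)$ span at least three distinct lines.
\end{lemma}

\begin{proof}
Write $R\Phi=\phi\,dz$. A flat section $s$ satisfies $D_zs=-\phi s/\zeta$ and $D_{\bar z}s=-\zeta\phi^*s$. Hence
\begin{equation}\label{e:sub}
\partial_z|s|^2=-(\zeta^{-1}+\bar\zeta)\,h(\phi s,s),\qquad
\partial_z\partial_{\bar z}|s|^2=(1+|\zeta|^2)\big(|\phi^*s|^2+|\zeta|^{-2}|\phi s|^2\big).
\end{equation}
By Cauchy--Schwarz, $\log|s|^2$ is subharmonic.

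Suppose all $s_v$ are multiples of one section $s$. Then $\partial\log|s|^2$ descends to $\mathcal C'$. By \eqref{e:jost} it is asymptotic to $R(\zeta^{-1}+\bar\zeta)m_p\,dz/z$ at $p$. Stokes' theorem gives
\[
0\le\int\partial_z\partial_{\bar z}\log|s|^2\,d^2z=-\pi R(\zeta^{-1}+\bar\zeta)\sum_pm_p .
\]
This is impossible, since $|\arg\zeta|<\frac\pi2+\vartheta_0$ and $|\arg\sum m_p|<\frac\pi2-4\vartheta_0$.

Suppose there are exactly two lines, and let $J$ be the flat involution that has them as eigenlines. The monodromy preserves $J$ up to sign, so $|J|^2$ descends to $\mathcal C'$. Consider the admissible rays of a fixed direction that start on a compact piece of the boundary of a horoball. They cover the end. By Gronwall's inequality every flat section is $O(|e^{Rw_v/\zeta+R\zeta\overline{w_v}}|)$ on them. One eigenline of $J$ is spanned by $s_v$, so $J$ is bounded by \eqref{e:jost}. By \eqref{e:sub} for $\operatorname{End}E$, the function $|J|^2$ is subharmonic. It is therefore constant, and then $[\Phi,J]=0$. So $\Phi$ is everywhere diagonalisable, which is false at a simple zero of $q$.
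\end{proof}

\subsection{The Darboux property}

For a tangent vector $\nu$ write $u_\nu=(\partial_\nu\log\lambda_e)_e$. Then $\epsilon u_\nu=\partial_\nu\log\X$.

\begin{proposition}\label{p:darboux}
For every $R>0$ one has $\varpi(\zeta)(\nu,\nu')=\langle u_\nu(\zeta),u_{\nu'}(\zeta)\rangle$ on $S$.
\end{proposition}

\begin{proof}
It suffices to treat those $\zeta$ for which no $a_e$ vanishes and each local monodromy has distinct eigenvalues. Put $A=\partial_\nu\nabla$, $u=u_\nu$ and $\dot s_v=\partial_\nu s_v$, and use primes for $\nu'$.

On an end the bundle $\mathfrak{sl}(E)$ splits into three flat line bundles with bounded projections. The form $A$ is closed and decays exponentially. It has an exponentially decaying primitive: on the two summands with nontrivial holonomy integrate around the circles, and on the third integrate from infinity. Use this primitive, cut off, as an infinitesimal gauge transformation. Neither side of the formula changes, and $A$ becomes compactly supported.

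Near $v$ the section $\dot s_v$ is now flat. It has the same monodromy eigenvalue as $s_v$, so it is a multiple of $s_v$. After changing $u$ by an element of $K$ we may assume $\dot s_v=0$ near $v$. Do the same for $\nu'$.

For a triangle $\Delta$ let $G_\Delta$ be the traceless solution of $\nabla G_\Delta=-A$ on the universal cover with
\[
\dot s_v-G_\Delta s_v=c_{\Delta,v}\,s_v\qquad\text{for the three vertices of }\Delta,
\]
where the $c_{\Delta,v}$ are constants. It exists and is unique, because the left sides are flat and the three lines are distinct. For a side $vv'$ of $\Delta$ we get $u_{vv'}=c_{\Delta,v}+c_{\Delta,v'}$.

Let $\Delta_+=v_1v_2v_3$ and $\Delta_-=v_3v_4v_1$ be adjacent to $e$. Let $J_e$ act by $1$ on $s_1$ and by $-1$ on $s_3$. Solving for the constants gives
\[
G_{\Delta_+}-G_{\Delta_-}=(c_{\Delta_-,1}-c_{\Delta_+,1})J_e=-\tfrac12(\epsilon u)_eJ_e .
\]
Near a vertex $v$ we have $G'_\Delta s_v=-c'_{\Delta,v}s_v$. Therefore
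\[
\int_{v_3}^{v_1}\tr(J_eA')=-\big[\tr(J_eG'_{\Delta_+})\big]_{v_3}^{v_1}=2u'_e .
\]
Finally $-\tr(A\wedge A')=d\tr(G_\Delta A')$ on $\Delta$. Summing over the triangles of $\mathcal C'$ gives
\[
-\int\tr(A\wedge A')=-\sum_e(\epsilon u)_eu'_e=\langle u,u'\rangle .\qedhere
\]
\end{proof}

Both $\varpi(\zeta)$ and the pairing have rank $2r$. So at each $\zeta$ where no $a_e$ vanishes,
\begin{equation}\label{e:span}
\nu\mapsto u_\nu(\zeta)\quad\text{maps }T_x\M'\otimes_\R\C\text{ onto }\C^T/K,\text{ with kernel }\ker\varpi(\zeta).
\end{equation}

\section{The Riemann--Hilbert problem}\label{s:RH}

\subsection{Formulation}

Let $v$ be an end of $e$, lying over a marked point of valence $d$. Let $e_1,\dots,e_d=e$ be the edges that follow $e$ counterclockwise around $v$. For $e=vv'$ define
\begin{equation}\label{e:F}
Q_{v,e}=\frac{1+\X_{e_1}+\X_{e_1}\X_{e_2}+\dots+\X_{e_1}\cdots\X_{e_{d-1}}}{1-\X_{e_1}\cdots\X_{e_d}},\qquad
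F_e(\X)=1+\X_e\,Q_{v,e}\,Q_{v',e}.
\end{equation}
The function $F_e-1$ is holomorphic near the point where all $\X_{e'}$ vanish, and is zero there. The same holds in the variables $\X_{e'}^{-1}$. If $\X$ has the form \eqref{e:X}, the factors $a_{e'}$ cancel in $\X_{e_1}\cdots\X_{e_d}$. So by \eqref{e:small} the denominators do not vanish on $S\cap-S$.

Let $a\in\mathcal A^T$ be any vector with $a_e(0),a_e(\infty)\ne0$. Put $\lambda_{vv'}=a_e\lambda^\sfl_{vv'}$ on the lifted edges. Where these are nonzero there are vectors $\sigma_v\in\C^2$ with $\sigma_v\wedge\sigma_{v'}=\lambda_{vv'}$. They are built one triangle at a time and are unique up to $SL(2,\C)$. For arbitrary cusps, $\lambda_{vv'}:=\sigma_v\wedge\sigma_{v'}$ is then a Laurent polynomial in the values on the edges.

\begin{definition}\label{d:RH}
Such a vector $a$, with $\X$ defined by \eqref{e:X}, is a \emph{solution of the Riemann--Hilbert problem} if
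\begin{itemize}
\item[(RH1)] $a_e\,a_e^*=F_e(\X)$ on $S\cap-S$ for all $e$;
\item[(RH2)] $a(0)=\exp y$ for some $y\in W$;
\item[(RH3)] all $\lambda_{vv'}$ are holomorphic on $S$.
\end{itemize}
\end{definition}

The harmonic metric does not enter this definition. Condition (RH3) is empty if the $a_e$ have no zeros. In general it contains the Bethe equations. Indeed $\lambda_{13}\lambda_{24}=\lambda_{14}\lambda_{23}(1+\X_e)$. So if $a_e(\zeta_0)=0$ and the functions of the four sides do not vanish at $\zeta_0$, then $\X_e(\zeta_0)=-1$.

\begin{proposition}\label{p:solves}
For every $R>0$ the Wronskians of Proposition \ref{p:jost} are a solution.
\end{proposition}

\begin{proof}
Only (RH1) remains. The computation follows that of the spectrum generator in \cite{GMN13}. Define the antilinear map $j$ of $E$ by $s\wedge js'=h(s,s')$. It conjugates $\nabla(\zeta)$ to $\nabla(-1/\bar\zeta)$, and $js\wedge js'=\overline{s\wedge s'}$. For $\zeta\in S\cap-S$ the section $b_v(\zeta)=js_v(-1/\bar\zeta)$ is thus flat, and $s_v\wedge b_v=1$ by \eqref{e:jost}. The Pl\"ucker relation gives
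\[
a_ea_e^*=(s_1\wedge s_3)(b_1\wedge b_3)=1-(s_1\wedge b_3)(s_3\wedge b_1).
\]

We may assume that no $a_{e'}$ vanishes at $\zeta$. Index the neighbours of $v_1$ counterclockwise by $N\in\mathbb Z$, so that $v_2,v_3,v_4$ have indices $-1,0,1$. Their small flat sections are proportional to $b_1+t_Ns_1$ for some numbers $t_N$, and
\[
\X_{e_N}=\frac{t_N-t_{N+1}}{t_{N-1}-t_N}.
\]
Both $s_1$ and $b_1$ are eigenvectors of the monodromy about $v_1$. So $t_{N+d}$ is a fixed multiple of $t_N$, and the factor must be $\X_{e_1}\cdots\X_{e_d}$. Summing the differences $t_N-t_{N+1}$ for $0\le N<d$ gives $t_0=(t_0-t_1)Q_{v_1,e}$.

Now $s_3\wedge b_1=\lambda_{13}t_0$ and $t_0-t_1=\lambda_{34}/\lambda_{13}\lambda_{14}$. Hence $s_3\wedge b_1=Q_{v_1,e}\lambda_{34}/\lambda_{14}$. In the same way $s_1\wedge b_3=Q_{v_3,e}\lambda_{12}/\lambda_{32}$. Their product is $-\X_eQ_{v_1,e}Q_{v_3,e}$.
\end{proof}

\subsection{Integral equations}

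\begin{proposition}\label{p:int}
Every solution has finitely many zeros in $\overline\HH$. If none lies on $\partial\HH$, it satisfies \eqref{e:int}.
\end{proposition}

\begin{proof}
The zeros do not accumulate in $S\cup\{0,\infty\}$. By \eqref{e:small}, $F_e(\X)\to1$ exponentially fast at both ends of both rays of $i\R$. Thus $a_e(0)\overline{a_e(\infty)}=1$, and $d\log F_e$ decays exponentially at these ends.

Put $b(\zeta)=\prod_j(1-\zeta/\zeta_{e,j})/(1+\overline{\zeta_{e,j}}\zeta)$, so that $bb^*$ is constant. Let $G=\log(a_e/b)$ with $G(0)=y_e$. It is holomorphic on $\HH$ and continuous on its closure in $\mathbb{CP}^1$. The same holds for $G^*$ on $-\HH$, and $d(G+G^*)=d\log F_e$ on $i\R$. Cauchy's formula and an integration by parts give
\[
G'(\zeta)=-\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{(G+G^*)(\zeta')}{(\zeta'-\zeta)^2}\,d\zeta'
=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{d\log F_e}{\zeta-\zeta'} .
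\]
Integration from $0$ gives the first formula in \eqref{e:int}.

The measure $\mu_e$ has total mass $0$, and integer mass on each ray. Letting $\zeta\to+\infty$ we get $\log|a_e(\infty)|=\Re y_e-\Re\int\log|\zeta'|\,d\mu_e$. The integral is real, since $F_e(\X)^*=F_e(\X)$ by (RH1). Now use $|a_e(0)a_e(\infty)|=1$.
\end{proof}

A small rotation of $\HH$ inside $S$ moves $\partial\HH$ off the zeros and does not change $a$.

\begin{proposition}\label{p:large}
Locally uniformly in $x$ there are $R_0,c,c'>0$ such that the following holds for $R\ge R_0$. The Wronskians satisfy $\|\log a\|=O(e^{-cR})$. They form the only solution with $\|\log a\|\le c'$, and are obtained by iteration. The functions $y$ and $k$ extend holomorphically to a fixed complexified neighbourhood of $x$, with bounds independent of $R$.
\end{proposition}

\begin{proof}
Along the paths used for \eqref{e:aY} one has $\rho\ge c(1+|t|)$. By Lemma \ref{l:decay} and \eqref{e:bound}, $a_e/a_e(0)=1+O(e^{-cR})$ for $|\zeta|\le1$. Likewise $a_e/a_e(\infty)=1+O(e^{-cR})$ for $|\zeta|\ge1$. Since $|a_e(0)a_e(\infty)|=1$, we get $\Re y=O(e^{-cR})$. As $y\in W$, the same holds for $y$.

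Let $\Pi$ be the complex-linear extension of $(\Re|_W)^{-1}$. If $a=e^\xi$ is a solution with $\xi$ small, then $\xi(0)=y$, and integration by parts turns \eqref{e:int} into
\begin{equation}\label{e:fix}
\xi(\zeta)=-\Pi\Big(\frac1{4\pi i}\int_{i\R}\log F(\X^\sfl e^{\epsilon\xi})\frac{d\zeta'}{\zeta'}\Big)
-\frac1{2\pi i}\int_{i\R}\frac{\zeta}{\zeta'-\zeta}\log F(\X^\sfl e^{\epsilon\xi})\frac{d\zeta'}{\zeta'} .
\end{equation}
For any $\xi$ with $\|\xi\|\le1$ the right side continues to $S$. To see this, rotate the line inside $S\cap-S$ to a fixed angular distance from $\zeta$, and add the residue $\log F$ if $\zeta$ lies beyond it. By \eqref{e:small} we obtain a holomorphic map of the unit ball of $\mathcal A^T$ whose norm and Lipschitz constant are $O(e^{-cR})$. So it has a unique fixed point.

Up to constants, \eqref{e:small} persists on a fixed complexified neighbourhood of $x$. Hence the fixed point extends holomorphically to it, and so do $y=\xi(0)$ and $k=\frac1{2\pi i}\int\zeta'^{-2}\log F\,d\zeta'$.
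\end{proof}

Propositions \ref{p:solves}, \ref{p:int} and \ref{p:large} prove Theorem \ref{t:A}. Rearranging \eqref{e:fix} gives, for large $R$,
\begin{equation}\label{e:gmn}
\X_e(\zeta)=A_e\,\X^\sfl_e(\zeta)\exp\Big[-\frac1{4\pi i}\sum_{e'}\epsilon_{ee'}\int_{i\R}\frac{d\zeta'}{\zeta'}\frac{\zeta'+\zeta}{\zeta'-\zeta}\log F_{e'}(\X(\zeta'))\Big],\qquad|A_e|=1 .
\end{equation}
Phases of this kind also occur in \cite{Hol}. Here they are fixed, as functions of $x$ and $R$, by the condition $y\in W$.

\subsection{Uniqueness for all $R$}

We need two lemmas. The first controls the behaviour at $\zeta=0$. In it $\HH'$ is a half-plane and $S'\subset S$ is a slightly larger sector with the same axis.

\begin{lemma}\label{l:exp}
Let $\xi$ be holomorphic and bounded by $M$ on the parts $|\zeta|<r_0$ and $|\zeta|>1/r_0$ of $S'$. Suppose $|\xi+\xi^*|\le M|\zeta|^3$ on $S'\cap-S'$ for $|\zeta|<r_0$. Then $\xi=\xi_0+\xi_1\zeta+O(M\zeta^2)$ near $0$ in $\overline{\HH'}$, with $\xi_0,\xi_1=O(M)$.
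\end{lemma}

\begin{proof}
Let $\phi(\arg\zeta)$ be a cut-off function supported in $S'$ and equal to $1$ near $\overline{\HH'}$. Then $G=\phi\xi-(1-\phi)\xi^*$ is bounded on $|\zeta|<r_0$. The form $\bar\partial G=(\xi+\xi^*)\bar\partial\phi$ is $O(M|\zeta|^2)$, and its support has positive angular distance from $\HH'$. So $G$ is the sum of a bounded holomorphic function and the Cauchy transform of $\bar\partial G$. In the latter insert
\[
\frac1{\zeta'-\zeta}=\frac1{\zeta'}+\frac\zeta{\zeta'^2}+\frac{\zeta^2}{\zeta'^2(\zeta'-\zeta)} .\qedhere
\]
\end{proof}

The second lemma shows that the pairing has no poles at the zeros of the Wronskians. Regard a meromorphic $\C^T$-valued function $u$ as a first order variation of the $\log\lambda_e$. Call it \emph{regular} if the induced variation of every $\lambda_{vv'}$ is holomorphic. Each $u_\nu$ is regular.

\begin{lemma}\label{l:reg}
If $u$ and $u'$ are regular, then $\langle u,u'\rangle$ is holomorphic. If $u$ is regular and has values in $K$, then $u$ is holomorphic.
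\end{lemma}

\begin{proof}
Fix $\zeta_0$. By Lemma \ref{l:three} there are cusps $v',v''$ with $\lambda_{v'v''}(\zeta_0)\ne0$. Near $\zeta_0$ we can take $\sigma_v=(\lambda_{vv''}/\lambda_{v'v''},\,\lambda_{v'v})$. The monodromy is determined by $g\cdot\sigma_v=\chi(g,v)\sigma_{gv}$ for $v=v',v''$. So a regular variation comes from holomorphic variations of all the vectors and of the monodromy.

For three vectors with pairwise wedge products $\lambda_{12},\lambda_{23},\lambda_{31}$ let
\[
\omega_{123}=d\log\lambda_{12}\wedge d\log\lambda_{23}+d\log\lambda_{23}\wedge d\log\lambda_{31}+d\log\lambda_{31}\wedge d\log\lambda_{12}.
\]
Then $\langle u,u'\rangle=\sum_\Delta\omega_\Delta(u,u')$. The form $\omega$ is alternating in its indices. It also satisfies $\omega_{123}+\omega_{134}=\omega_{124}+\omega_{234}$, since by the Pl\"ucker relation the difference is $\pm\,d\log\X\wedge d\log(1+\X)$ for the cross ratio $\X$.

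Subdivide the triangulation barycentrically. Choose a constant vector at one new vertex in each orbit, and extend by the monodromy. Every new edge joins a new vertex to a vertex in a different orbit, and $\sigma_v(\zeta_0)\ne0$. So for generic choices all new wedge products are nonzero at $\zeta_0$. By the identity above, $\omega_\Delta$ is the sum of the six new terms and of three terms $\omega_{vv'o}$, where $o$ is the midpoint of the side $vv'$. The latter cancel between adjacent triangles. The remaining sum is holomorphic at $\zeta_0$.

If $u_e=c_p+c_{p'}$ with meromorphic $c$, then the variation of each $\lambda_{vv'}$ is $(c_p+c_{p'})\lambda_{vv'}$. So $c_p+c_{p'}$ is holomorphic at $\zeta_0$ whenever $\lambda_{vv'}(\zeta_0)\neq0$. Applied to three cusps with distinct lines, this shows that their $c_p$ are holomorphic. Every other cusp has a nonzero wedge product with one of these three.
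\end{proof}

\begin{proposition}\label{p:rigid}
Fix $x$ and $R>0$. Let $R_N\to R$, and let $a^N$ be solutions for the parameters $R_N$ with $a^N\to a(R)$ in $\mathcal A^T$. Then $a^N=a(R_N)$ for large $N$.
\end{proposition}

\begin{proof}
Suppose that $a^N\ne a(R_N)$ along a subsequence. Write $a=a(R)$. Choose $\HH'\subset S'\subset S$ so that no $a_e$ vanishes on the closure of $S'\cap-S'$.

\emph{Step 1: a nonzero solution of the linearised problem.} Let $M_N=\sup_{\HH'}|a^N-a(R_N)|>0$. On $\HH'\cap-S'$ the relation $a^*=F(\X)/a$ expresses $a^*$ as a uniformly Lipschitz function of $a$. Hence $|a^N-a(R_N)|\le CM_N$ on all of $S'$. After passing to a subsequence, $(a^N-a(R_N))/M_N$ converges locally uniformly on $S'$ to some $\dot a$.

Near $0$ and $\infty$ the functions $\xi_N=M_N^{-1}\log(a^N/a(R_N))$ are uniformly bounded. By (RH1) and \eqref{e:small} we have $\xi_N+\xi_N^*=O(e^{-c/|\zeta|})$ uniformly in $N$. Lemma \ref{l:exp} applies to $\xi_N$ on $\HH'$ and to $\xi_N^*$ on $-\HH'$. It shows that the convergence is uniform on $\HH'$, so $\dot a\ne0$.

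Put $\xi=\dot a/a$. On $\overline{\HH'}$ we have $\xi=\xi(0)+O(\zeta)$ near $0$ and $\xi=\xi(\infty)+O(1/\zeta)$ near $\infty$. By (RH2) and (RH1),
\begin{equation}\label{e:ends}
\xi(0)\in W,\qquad\xi(\infty)=-\overline{\xi(0)} .
\end{equation}
The difference quotients of each $\lambda_{vv'}$ converge uniformly on small circles around the zeros of $a$. By (RH3) they are holomorphic inside. So $\xi$ is regular. Finally, (RH1) gives on $S'\cap-S'$
\[
\xi^*=\mathcal L\xi,\qquad\text{where}\quad\mathcal Lu=-u+\frac{\partial\log F}{\partial\log\X}\,\epsilon u .
\]

\emph{Step 2: its pairing with tangent vectors is constant.} For a real tangent vector $\nu$ consider
\[
\phi_\nu(\zeta)=\langle\xi,u_\nu\rangle=\sum_e\xi_e\,\partial_\nu\log\X_e .
\]
It is holomorphic on $S'$ by Lemma \ref{l:reg}. Differentiating $\lambda_e\lambda_e^*=F_e(\X)$ gives $u_\nu^*=\mathcal Lu_\nu$. From $\varpi^*=\varpi$ and Proposition \ref{p:darboux} we get $\langle\mathcal Lu_\nu,\mathcal Lu_{\nu'}\rangle=\langle u_\nu,u_{\nu'}\rangle$. Since $\mathcal LK=K$, it follows from \eqref{e:span} that $\mathcal L$ preserves the pairing. Thus $\phi_\nu^*=\phi_\nu$ on $S'\cap-S'$, and $\phi_\nu$ extends holomorphically to $\C^\times$.

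Near $0$ in $\overline{\HH'}$ we have $\phi_\nu=\pi R\zeta^{-1}\sum_e\xi_e(0)\partial_\nu Z_e+O(1)$. The residues are fixed, so $\pi\partial_\nu Z=\epsilon[\eta']$ for the odd holomorphic form $\eta'=\partial_\nu q/2q^{1/2}$. By Lemma \ref{l:lin},
\begin{equation}\label{e:iso}
\sum_eu_e\,dZ_e=0\qquad\text{for all }u\in W.
\end{equation}
So by \eqref{e:ends} the pole at $0$ is absent. The conjugate relation removes the pole at $\infty$. Hence $\phi_\nu$ is bounded on $\overline{\HH'}$, and by symmetry on $\C^\times$. It is therefore constant.

\emph{Step 3: it vanishes.} Extend $\nu\mapsto\phi_\nu$ complex-linearly. By \eqref{e:span} this functional vanishes on $\ker\varpi(\zeta)$ for all generic $\zeta$. Two such kernels span the complexified tangent space, so $\phi_\nu=0$ for all $\nu$. By \eqref{e:span} again, $\xi$ has values in $K$.

Then $\xi$ is holomorphic by Lemma \ref{l:reg}, and $\xi^*=\mathcal L\xi=-\xi$. So $\xi$ extends to a bounded holomorphic function on $\C^\times$. It is constant, and by \eqref{e:ends} its value lies in $W\cap i\R^T=0$. This contradicts $\dot a\neq0$.
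\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Analyticity is part of Proposition \ref{p:jost}. The graph of $a(R)$ is closed and connected, and it is open in the set of all solutions by Proposition \ref{p:rigid}. A continuous family that tends to $1$ meets the graph for large $R$ by Proposition \ref{p:large}. So it is contained in the graph.
\end{proof}

\begin{remark}\label{r:other}
Some rule for selecting a solution is necessary. For example, multiplying all $a_e$ by $(1-\zeta)^2/(1+\zeta)^2$ gives another solution. On closed surfaces there are also real sections of the twistor space that are not twistor lines \cite{BHR}. Theorem \ref{t:B} shows that continuity in $R$ is a sufficient rule.
\end{remark}

\subsection{Zeros for small $R$}

\begin{proof}[Proof of Theorem \ref{t:C}]
Choose an edge $e$ that joins two distinct marked points $p_1,p_2$. Take the weights $(\alpha_1,\dots,\alpha_4)=\frac1{10}(1,1,2,3)$. Choose standard generators of $\pi_1(\mathcal C')$, based on $e$, of which the first two run along $e$.

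We construct unitary representations $M_1M_2M_3M_4=1$ in which $M_p$ has eigenvalues $e^{\pm2\pi i\alpha_p}$. For small $t\in\C$ let the eigenlines of $M_1$ and $M_2$ that belong to the weights $\alpha_1,\alpha_2$ be spanned by $(1,0)$ and $(1,t)$. At $t=0$ the product $M_1M_2$ has eigenvalues $e^{\pm2\pi i/5}$. There is a nondegenerate spherical triangle with sides $\frac{2\pi}{10}(2,2,3)$. Hence we can choose noncommuting $M_3,M_4$ continuously in $t$. By \cite{MS} these irreducible representations give a continuous family of stable parabolic bundles $E_t$.

By Serre duality and stability, the Higgs fields on $E_t$ with the given residue eigenvalues form an affine line $\Phi_0+\C\Psi$. These lines vary continuously with $t$. The map $\Phi\mapsto\frac12\tr\Phi^2$ from such a line to the Hitchin base, which is also an affine line, is polynomial. If it were constant, then $\tr\Psi^2=\tr\Phi_0\Psi=0$, and $\Phi_0$ would preserve the line bundle $\ker\Psi$. Its eigenvalue there would be a $1$-form with residues $\pm m_p$, contrary to $\sum\pm m_p\neq0$. So the map is onto. We obtain a continuous family $x_t\in\M'$ with underlying bundles $E_t$, such that $x_0$ lies over $q$.

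For $R>0$ the section $s_v(1)$ is an eigenvector of the local monodromy, with the same eigenvalue as $s_v^\sfl(1)$. As $R\to0$ this tends to the simple eigenvalue that belongs to the weight $\alpha_p$. By Proposition \ref{p:ift} the two lines attached to the ends of $e$ are therefore continuous in $(t,R)$ up to $R=0$. At $R=0$ the difference of their slopes is $t$, which has winding number one on small circles. So for each small $R$ the two lines coincide at some $t=t_R$, with $t_R\to0$. At $x_R=x_{t_R}$ we have $a_e(1)=0$.

Suppose all $\X_{e'}$ were finite and nonzero at $\zeta=1$. Then there are $g_\zeta\in PGL(2,\C)$ after whose application the monodromy and the lines converge as $\zeta\to1$, with adjacent limiting lines distinct. The two lines at $e$ collide, so $g_\zeta$ is unbounded. By the Cartan decomposition, the monodromy at $\zeta=1$ then has an invariant line. But for small $R$ it is close to an irreducible representation, hence irreducible.
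\end{proof}

\section{The twistorial description of the $L^2$-metric}\label{s:metric}

In this section we prove Theorem \ref{t:D}.

\subsection{The exact formula}

The twistorial form is \eqref{e:sf} with $\lambda$ in place of $\lambda^\sfl$. By Proposition \ref{p:darboux} it equals $\varpi(\zeta)$. These forms determine the metric, so the twistorial metric is $g_{L^2}$. Since $\lambda_e=a_e\lambda_e^\sfl$, we have
\[
\varpi-\varpi^\sfl=\sum_ed\log a_e\wedge d\log\X^\sfl_e+\frac12\sum_{e,e'}\epsilon_{ee'}\,d\log a_e\wedge d\log a_{e'} .
\]
By \eqref{e:int}, $\log a_e=y_e-k_e\zeta+O(\zeta^2)$ as $\zeta\to0^+$. Choose the branch of $\log a$ near $\infty$ with limit $-\bar y$. Then Lemma \ref{l:exp} applies to $\log a$ and to all its derivatives in $x$. So $k$ is smooth in $x$, and the expansion may be differentiated.

The coefficient of $\zeta^{-1}$ in $\varpi-\varpi^\sfl$ is $\pi R\sum dy_e\wedge dZ_e$, which vanishes by \eqref{e:iso}. So the two metrics have the same $\Omega$ and hence the same complex structure $I$. The coefficient of $\zeta^0$ gives \eqref{e:metric}.

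\subsection{The limit $R\to\infty$}

We first express $k$ through a conserved current, of the kind used in \cite{AGM}. On $\Sigma$, away from the zeros and poles, consider the odd form
\[
\tau=\frac1{4R}\tr(B^2)\,dw-\frac R4\tr(\psi^2)\,d\bar w .
\]
We have $B^2=-\frac14(D_w\varphi)^2$, $\tr\psi^2=4-2\tr\varphi\varphi^*$ and $D_{\bar w}D_w\varphi=R^2[[\varphi,\varphi^*],\varphi]$. Hence
\[
\partial_{\bar w}\tr B^2=2R^2\tr(\varphi^*D_w\varphi)=-R^2\partial_w\tr\psi^2,
\]
so $\tau$ is closed.

Let $\zeta\to0^+$ in \eqref{e:volt} along the edge $e$. Then $Y_2/\zeta$ is bounded and converges to $B_{21}/2R$. By dominated convergence,
\[
Y_1(-\infty)=1+\zeta\int\Big(\frac{B_{12}B_{21}}{2R}+R\psi_{11}\Big)dt+o(\zeta)=1+\zeta[\tau]_e+o(\zeta),
\]
where we used $\psi_{11}=\frac12\tr\varphi\psi=-\frac14\tr\psi^2$. Thus $k=-[\tau]$. Being odd, $\tau$ has no period around a ramification point. We can therefore cut it off there by an exact odd form, and \eqref{e:alt} gives
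\[
(\epsilon k)_e=-\oint_{\gamma_e}\tau,\qquad(\epsilon y)_e=\oint_{\gamma_e}\eta .
\]

The open discs of radius $\ell/2$ about the zeros are embedded and disjoint. Push $\gamma_e$ out of them, keeping its length bounded. The form $\tau$ is quadratic in $B$ and $\psi$, so Lemma \ref{l:decay} gives $\epsilon k=O(R^2e^{-4R\ell})$. For a $D^\circ$-parallel section $f$ of $L$ we have $\Re\oint_{\gamma_e}\eta=-\oint_{\gamma_e}d\log|f|_h$. By \eqref{e:norm} this obeys the same bound. A holomorphic form is controlled by the real parts of its periods. Therefore
\begin{equation}\label{e:yk}
|\epsilon y|+|\epsilon k|\le CR^2e^{-4R\ell(x)} .
\end{equation}

It remains to estimate the derivatives. Affine maps between the strips show that $\ell$ is locally Lipschitz in $x$. So \eqref{e:yk} holds with the same $\ell(x)$, and a larger constant, on each coordinate segment of length $2/R$ centred at $x$. By Proposition \ref{p:large}, the Taylor polynomials of $\epsilon y$ and $\epsilon k$ of degree $\lceil R\rceil$ approximate them on this segment up to $(C/R)^R$. This is smaller than the right side of \eqref{e:yk} for large $R$. Bernstein's inequality at the midpoint now gives
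\[
|d(\epsilon y)|+|d(\epsilon k)|\le CR^4e^{-4R\ell(x)} .
\]
The forms $dZ$ and $d\theta$ take values in the image of $\epsilon$. Hence \eqref{e:metric} depends on $y$ and $k$ only through $\epsilon y$ and $\epsilon k$. It follows that
\[
g_{L^2}-g_\sfl=(\omega_I-\omega^\sfl_I)(\cdot,I\cdot)=O(R^5e^{-4R\ell(x)}),
\]
which completes the proof of Theorem \ref{t:D}.\qed

\end{document}
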